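# Hecke Modifications and the Least Component of a Tensor Product

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every tensor product of irreducible representations of a simply laced complex reductive group has a least component in the dominance order. Its highest weight is the splitting type of an explicit generic bundle on the projective line, so the product contains an invariant if and only if this bundle is trivial. As a consequence, every homomorphism between simply laced groups induces a map between the tensor product semigroups of the dual groups. The proof expresses values of a level one theta function as degrees of projective varieties built from Nakajima's quiver varieties.

## 1. Introduction

Let $G$ be a connected complex reductive group whose root system is simply laced, and fix a maximal torus and a Borel subgroup $T\subset B$. Let $Y$ be the lattice of cocharacters of $T$, $Y^+$ its dominant part, and $Q$ the coroot lattice. We write $\overline\gamma$ for the dominant Weyl conjugate of $\gamma\in Y$, and $\mu\le\nu$ if $\nu-\mu$ is a sum of positive coroots. Each $\lambda\in Y^+$ is the highest weight of an irreducible representation $V(\lambda)$ of the dual group $G^\vee$, and we put
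$$
[\lambda_1,\dots,\lambda_n]^{G^\vee}:=\dim\bigl(V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)\bigr)^{G^\vee}.
$$

A sequence $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_n)$ also determines a family of $G$-bundles on $\mathbb P^1$, obtained from the trivial bundle by Hecke modifications. Choose distinct points $\mathbf z=(z_1,\dots,z_n)$ with local coordinates $t_i$, and choose $\mathbf g=(g_1,\dots,g_n)\in G^n$. Let $\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ be the bundle whose local sections are the rational maps $s$ from $\mathbb P^1$ to $G$ that are regular away from the $z_i$ and such that
$$
t_i^{\lambda_i}g_i^{-1}s\ \text{ is regular at } z_i. \tag{1.1}
$$
By Grothendieck's theorem [G], every $G$-bundle on $\mathbb P^1$ is isomorphic to $\mathcal E(\eta;0,1)$ for a unique $\eta\in Y^+$, called its *type*. Let $\theta=\theta(\boldsymbol\lambda)$ be the type of $\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ for generic $\mathbf z$ and $\mathbf g$.

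Our main result, Theorem 3.4 below, states that
$$
V(\theta)\text{ occurs in }V(\lambda_1)\otimes\cdots\otimes V(\lambda_n),\ \text{ and }\ \nu\ge\theta\text{ for every }V(\nu)\text{ that occurs.} \tag{1.2}
$$
In particular, it describes the tensor product semigroup exactly:
$$
[\lambda_1,\dots,\lambda_n]^{G^\vee}\neq0\iff \mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)\text{ is trivial for some }\mathbf z,\mathbf g. \tag{1.3}
$$
The weights need not be regular, and they are not dilated.

For example, let $G=\mathrm{GL}_N$, and regard $g_i$ as a basis of $\mathbb C^N$. Consider the rational functions with values in $\mathbb C^N$, regular away from the $z_i$, whose $j$th coordinate in the basis $g_i$ has a pole of order at most $\lambda_{i,j}$ at $z_i$. They define a vector bundle $\mathcal O(\theta_1)\oplus\cdots\oplus\mathcal O(\theta_N)$. For generic choices, $(\theta_1\ge\cdots\ge\theta_N)$ is the least highest weight in the tensor product.

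For $n=2$, (1.2) recovers the smallest component of Parthasarathy, Ranga Rao and Varadarajan [PRV]. For $\mathrm{GL}_N$, the criterion (1.3) is a relative of the determinantal constructions of invariants due to Derksen and Weyman [DW] and Belkale [Bk]. We are not aware of such a criterion in type $E$, or of an earlier proof that a least component exists for any number of factors.

Kumar and Stembridge [KS] showed that an isogeny in positive characteristic relates the tensor product multiplicities of two complex groups. The criterion (1.3) gives a counterpart for arbitrary homomorphisms. If $f:H\to G$ is a homomorphism of simply laced groups, then
$$
[\mu_1,\dots,\mu_n]^{H^\vee}\ne0\ \Longrightarrow\ \bigl[\,\overline{f\mu_1},\dots,\overline{f\mu_n}\,\bigr]^{G^\vee}\neq0. \tag{1.4}
$$
When $H$ is a torus, this is the simply laced case of the PRV conjecture, proved by Kumar [K] and Mathieu [M]. In Section 4 we derive (1.4), and we show that $\theta$ can be reached from any other highest weight by subtracting one root at a time. We also obtain a partial result on the Kapovich–Millson saturation conjecture. We do not prove that conjecture in type $E$ (see Remark 4.5(b)).

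The proof has two parts. The first uses the theta function of level one (cf. [F]), which we realize on the Frenkel–Kac lattice modules. It restricts to an invariant form on the tensor product, and this form is nonzero precisely when the generic bundle is trivial. This gives one direction of (1.3).

The second part shows that this particular form is nonzero as soon as any invariant exists. For $n=3$, we evaluate it on the fundamental classes of Nakajima's Lagrangian varieties, and we find the degrees of certain projective varieties. A degeneration then treats all $n$. The link between quiver varieties and vertex operators goes back to Grojnowski and Nakajima, and residue formulas of the kind we use for Hecke correspondences appear in the work of Neguţ [Ne].

## 2. The theta function

Definition (1.1) makes sense for arbitrary $\gamma_i\in Y$ in place of $\lambda_i$, and for $g_i\in G[[t_i]]$. It does not depend on the local coordinates. We take $t_i=z-z_i$, or $t_i=1/z$ if $z_i=\infty$. Unless stated otherwise, the $g_i$ are constant. For $w$ in the normalizer of $T$,
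$$
\text{the pairs }(w\gamma_i,\,g_i)\text{ and }(\gamma_i,\,g_iw)\text{ define the same bundle.} \tag{2.1}
$$

Let $U$ be a $G$-module and $\mathcal E=\mathcal E(\boldsymbol\gamma;\mathbf z,\mathbf g)$. The associated vector bundle $\mathcal E_U$ is the sheaf of rational $U$-valued functions satisfying the same conditions. If $\mathcal E$ has type $\eta$, then $\mathcal E_U\cong\bigoplus\mathcal O(\langle\chi',\eta\rangle)$, where $\chi'$ runs over the weights of $U$. Hence, if $U$ is irreducible with highest weight $\chi$,
$$
\langle\chi,\eta\rangle=\max\{m:H^0(\mathcal E_U(-m))\ne0\}. \tag{2.2}
$$
The class of $\eta$ in $Y/Q=\pi_1(G)$ is a topological invariant. Deforming the $g_i$ to $1$ shows that $\eta\equiv\sum\gamma_i \pmod Q$. By (2.2) and semicontinuity, the generic type $\theta(\boldsymbol\lambda)$ is well defined, and $\theta(\boldsymbol\lambda)\le\eta$ for every type $\eta$ in the family.

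**Lemma 2.1.** *Let $\nu\in Y^+$. Suppose that $\mathcal E=\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ becomes trivial when one more point is added, with data $(-\nu,1)$. Then $\theta(\boldsymbol\lambda)\le\nu$.*

*Proof.* Let $\mathcal E'$ be the new bundle, let $\eta$ be the type of $\mathcal E$, and let $U$ be irreducible with highest weight $\chi$. Since $t^{\langle\chi,\nu\rangle}U[[t]]\subset t^\nu U[[t]]$, the bundle $\mathcal E_U$ embeds in $\mathcal E'_U(\langle\chi,\nu\rangle)$. Thus $\langle\chi,\eta\rangle\le\langle\chi,\nu\rangle$ for all dominant $\chi$. As $\nu-\eta\in Q$, we get $\theta(\boldsymbol\lambda)\le\eta\le\nu$. ∎

The type $\theta(\boldsymbol\lambda)$ and the highest weights in the tensor product all lie in one coset of $Q$. This coset injects into the cocharacter lattice of the adjoint group, and both sides of (1.2) are compatible with products. So we assume from now until the end of Section 3 that $G$ is simple and adjoint.

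Normalize the invariant form on $\mathfrak g=\operatorname{Lie}G$ so that $(\alpha,\alpha)=2$ for all roots, and use it to identify $\mathfrak h=\operatorname{Lie}T$ with its dual. Then $Y$ and $Q$ are the weight and root lattices of $\mathfrak g$, and $V(\lambda)$ is the irreducible $\mathfrak g$-module of highest weight $\lambda$. We denote the simple roots by $\alpha_j$ and Chevalley root vectors by $E_\alpha$.

We recall the construction of Frenkel and Kac [FK]. Let $S$ be the symmetric algebra on the elements $h_{-k}=ht^{-k}$ ($h\in\mathfrak h$, $k\geq1$), and let
$$
L=\bigoplus_{\gamma\in Y}S\otimes e^\gamma .
$$
The central extension of $\mathfrak g((t))$ acts on $L$ at level one, as follows. For $k\ge1$, $h_{-k}$ acts by multiplication, and $h_k=ht^k$ acts as the derivation with $h_k(h'_{-m})=k\delta_{km}(h,h')$. The element $h$ acts on $S\otimes e^\gamma$ by $(h,\gamma)$. Finally, $E_\alpha t^m$ sends $p\otimes e^\gamma$ to the coefficient of $y^{-m-1}$ in
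$$
\pm\, y^{(\alpha,\gamma)}\exp\Bigl(\sum_{k\ge1}\frac{\alpha_{-k}y^k}{k}\Bigr)\exp\Bigl(-\sum_{k\ge1}\frac{\alpha_{k}y^{-k}}{k}\Bigr)p\otimes e^{\gamma+\alpha}, \tag{2.3}
$$
where the sign depends only on $\alpha$ and $\gamma$. The summands $L_{\gamma+Q}$ indexed by $Y/Q$ are the irreducible integrable modules of level one.

By (2.3), $E_\alpha t^m$ kills $e^\gamma$ when $m\ge-(\alpha,\gamma)$. Therefore
$$
u\,e^\gamma=(u_0,\gamma)\,e^\gamma\qquad\text{for all }u\in\mathfrak k_\gamma:=\operatorname{Ad}(t^{-\gamma})\,\mathfrak g[[t]], \tag{2.4}
$$
where $u_0$ is the constant term of $u$. In particular, $e^\gamma$ generates a copy of $V(\overline\gamma)$ under $\mathfrak g$. For dominant $\lambda$, we identify $V(\lambda)$ with the copy generated by $e^\lambda$.

The action of $\mathfrak g$ on $L$ is locally finite, and that of $t\mathfrak g[[t]]$ is locally nilpotent. So each $g\in G[[t]]$ gives an operator on $L_{\gamma+Q}$, defined up to a scalar. The operators $gug^{-1}$ and $\operatorname{Ad}(g)u$ differ by a scalar, which is zero if $g$ is constant.

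Let $\mathfrak g_{\mathbf z}$ be the Lie algebra of rational $\mathfrak g$-valued functions that are regular away from the $z_i$. It acts on
$$
\mathbf L=L_{\gamma_1+Q}\otimes\cdots\otimes L_{\gamma_n+Q}
$$
through the Laurent expansions at the $z_i$. The invariant linear forms on $\mathbf L$ are the conformal blocks of genus zero and level one. Their dimension is computed by the fusion ring ([TUY], [Be]), which here is the group ring of $Y/Q$. Thus, if $\sum\gamma_i\in Q$, there is a nonzero form
$$
\Theta:\mathbf L\to\mathbb C\quad\text{with}\quad\Theta(\mathfrak g_{\mathbf z}\mathbf L)=0.
$$
The next proposition is a version of the familiar fact that a theta function on $\mathbb P^1$ detects the trivial bundle.

**Proposition 2.2.** *Suppose that $\sum\gamma_i\in Q$ and $g_i\in G[[t_i]]$. Put $\mathcal E=\mathcal E(\boldsymbol\gamma;\mathbf z,\mathbf g)$ and $v=g_1e^{\gamma_1}\otimes\cdots\otimes g_ne^{\gamma_n}$.*

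(a) *If $\mathcal E$ is trivial, then $\Theta(v)\ne0$.*

(b) *If the $g_i$ are constant and $\Theta(v)\neq0$, then $\mathcal E$ is trivial.*

*Proof.* Put $\mathfrak l=\bigoplus\mathfrak g((t_i))$ and $\mathfrak k=\bigoplus\operatorname{Ad}(g_i)\mathfrak k_{\gamma_i}$. By (2.4), $v$ is an eigenvector of $\mathfrak k$. We also have
$$
H^0(\mathcal E_{\mathfrak g})=\mathfrak g_{\mathbf z}\cap\mathfrak k,\qquad H^1(\mathcal E_{\mathfrak g})=\mathfrak l/(\mathfrak g_{\mathbf z}+\mathfrak k).
$$

(a) Here $\mathfrak l=\mathfrak g_{\mathbf z}+\mathfrak k$. The central extension of $\mathfrak l$ acts irreducibly on $\mathbf L$, so the Poincaré–Birkhoff–Witt theorem gives $\mathbf L=\mathbb Cv+\mathfrak g_{\mathbf z}\mathbf L$. Since $\Theta\neq0$, we have $\Theta(v)\ne0$.

(b) Let $\eta$ be the type of $\mathcal E$, so that
$$
\mathcal E_{\mathfrak g}\cong(\mathfrak h\otimes\mathcal O)\oplus\bigoplus_\alpha\mathcal O((\alpha,\eta)).
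$$
Let $u\in\mathfrak g_{\mathbf z}\cap\mathfrak k$ be the section corresponding to $\eta\in\mathfrak h$. Let $u_i\in\mathfrak g$ be its value at $z_i$ in the frame $\operatorname{Ad}(g_it_i^{-\gamma_i})$. By (2.4),
$$
uv=\sum_i(u_i,\gamma_i)\,v.
$$

Differentiation of $\mathfrak g$-valued functions is a logarithmic connection on $\mathcal E_{\mathfrak g}$. In the same frame, its residue at $z_i$ is $-\operatorname{ad}\gamma_i$. Projecting to the summand $\mathcal O((\alpha,\eta))$ gives a logarithmic connection on that line bundle, whose residues must add up to $-(\alpha,\eta)$. Multiplying by $(\alpha,\eta)$ and summing over $\alpha$, we obtain
$$
\sum_i\operatorname{tr}(\operatorname{ad}u_i\operatorname{ad}\gamma_i)=\sum_\alpha(\alpha,\eta)^2.
$$
Thus $uv=(\eta,\eta)v$. Since $\Theta(uv)=0$ and $\Theta(v)\ne0$, we conclude that $\eta=0$. ∎

**Corollary 2.3.** *If $\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ has type $\eta$, then $V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$ has a component $V(\kappa)$ with $\kappa\le\eta$.*

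*Proof.* Choose a further point, with coordinate $t$. By the definition of type, the bundle has a section $s$ away from this point such that $k=st^{-\eta}$ lies in $G[[t]]$. Adding the point with data $(-\eta,k)$ makes $s$ a global section. By Proposition 2.2(a),
$$
\Theta(g_1e^{\lambda_1}\otimes\cdots\otimes g_ne^{\lambda_n}\otimes ke^{-\eta})\ne0.
$$
The vector $ke^{-\eta}$ lies in the $\mathfrak g[[t]]$-module $D$ generated by $e^{-\eta}$. By (2.4), $D$ is already generated from $e^{-\eta}$ by the $E_\alpha t^m$ with $\alpha>0$. So its weights are at least $-\eta$, and it is a sum of modules $V(\kappa)^*$ with $\kappa\le\eta$. As $\Theta$ is $\mathfrak g$-invariant, one of these $V(\kappa)$ occurs in the tensor product. ∎

For three points, $\Theta$ is easy to compute. Given $\lambda\in Y$, let $\operatorname{ev}_\lambda:S\to\mathbb C$ be the algebra homomorphism sending each $h_{-k}$ to $-(h,\lambda)$.

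**Lemma 2.4.** *Let $\lambda,\mu,\nu\in Y^+$. Suppose that $V(\mu)\subset L$ contains a vector $p\otimes e^{\nu-\lambda}$ with $\operatorname{ev}_\lambda(p)\ne0$. Then, for some $g\in G$, the bundle with data $(\lambda,1)$, $(\mu,g)$, $(-\nu,1)$ at any three distinct points is trivial.*

*Proof.* We may take the points to be $1,0,\infty$, in this order. For $k\geq1$, the function $hz^{-k}$ acts on $e^\lambda$ by $(h,\lambda)$, acts on the middle factor by $h_{-k}$, and kills $e^{-\nu}$. Hence
$$
\Theta\bigl(e^\lambda\otimes(p\otimes e^{\nu-\lambda})\otimes e^{-\nu}\bigr)=\operatorname{ev}_\lambda(p)\,\Theta(e^\lambda\otimes e^{\nu-\lambda}\otimes e^{-\nu}).
$$
The last factor is nonzero by Proposition 2.2(a), because the corresponding bundle is induced from a $T$-bundle of degree zero. The vectors $ge^\mu$ span $V(\mu)$, so $\Theta(e^\lambda\otimes ge^\mu\otimes e^{-\nu})\ne0$ for some $g$. Now apply Proposition 2.2(b). ∎

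## 3. The positivity argument

Fix $\mu\in Y^+$. We recall the quiver varieties of [N1] and [N2]. Given $\beta=\sum\beta_j\alpha_j$ with $\beta_j\in\mathbb Z^{\ge0}$, take vector spaces $M_j$ and $W_j$ of dimensions $\beta_j$ and $(\mu,\alpha_j)$. Write $l\sim j$ for adjacent nodes of the Dynkin diagram, and fix signs $\epsilon_{jl}=-\epsilon_{lj}$. Linear maps
$$
B_{lj}:M_j\to M_l\ \ (l\sim j),\qquad a_j:W_j\to M_j,\qquad b_j:M_j\to W_j
$$
determine sequences
$$
M_j\xrightarrow{\ \sigma_j\ }W_j\oplus\bigoplus_{l\sim j}M_l\xrightarrow{\ \tau_j\ }M_j,\qquad\sigma_j=(b_j,B_{lj}),\quad\tau_j=(a_j,\epsilon_{jl}B_{jl}).
$$
The triple $(B,a,b)$ is *stable* if no nonzero $B$-invariant graded subspace lies in $\ker b$. In that case each $\sigma_j$ is injective.

The variety $\mathfrak M(\beta)$ consists of the stable triples with all $\tau_j\sigma_j=0$, modulo $\prod\mathrm{GL}(M_j)$. It is smooth, and it carries tautological bundles $\mathcal M_j$. The conditions that $a=0$ and that $B$ be nilpotent define a projective subvariety $\mathfrak L(\beta)$ of pure dimension $\frac12\dim\mathfrak M(\beta)$.

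The Hecke correspondence $\mathfrak P_j\subset\mathfrak M(\beta)\times\mathfrak M(\beta+\alpha_j)$ consists of the pairs for which there is an embedding $M\subset M'$ compatible with $B$, $a$ and $b$. It is smooth [N2, §5]. We need two known results.

**(N)** *The space $\bigoplus_\beta H_{\mathrm{top}}(\mathfrak L(\beta),\mathbb C)$ is an irreducible $\mathfrak g$-module whose highest weight vector is the class of the point $\mathfrak L(0)$. Up to sign, its lowering operators are the convolutions $F_j$ with $\mathfrak P_j$* [N2, Theorem 10.2].

**(S)** *The multiplicity of $V(\lambda+\mu-\beta)$ in $V(\lambda)\otimes V(\mu)$ is the number of irreducible components of $\mathfrak L(\beta)$ at whose generic point*
$$
\dim\operatorname{coker}\tau_j\le(\lambda,\alpha_j)\quad\text{for all }j. \tag{3.1}
$$
Statement (S) combines Saito's realization of the crystal of $V(\mu)$ [S] with Kashiwara's tensor product rule [Ka].

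Let $x_{j,1},\dots,x_{j,\beta_j}$ be the Chern roots of the dual bundle $\mathcal M_j^*$. For $c\in H_{\mathrm{top}}(\mathfrak L(\beta),\mathbb C)$, define
$$
p_c=\int_c\Omega_\beta\in S,\qquad\text{where}\quad\Omega_\beta=\prod_{j,m}\exp\Bigl(-\sum_{k\ge1}\frac{(\alpha_j)_{-k}\,x_{j,m}^k}{k}\Bigr).
$$

**Proposition 3.1.** *The vector $p_c\otimes e^{\mu-\beta}$ lies in $V(\mu)\subset L$.*

*Proof.* The class of $\mathfrak L(0)$ gives $e^\mu$. By (N), it suffices to show that
$$
p_{F_jc}\otimes e^{\mu-\beta-\alpha_j}=\pm E_{-\alpha_j}\bigl(p_c\otimes e^{\mu-\beta}\bigr). \tag{3.2}
$$

Let $\mathcal C$ be the vector bundle $\operatorname{coker}\sigma_j$ on $\mathfrak M(\beta)$, and let $\pi:\mathbb P(\mathcal C)\to\mathfrak M(\beta)$ be its bundle of lines. For a point $M\subset M'$ of $\mathfrak P_j$, the map $\sigma'_j$ identifies $M'_j/M_j$ with a line in $\mathcal C$ on which $\tau_j$ vanishes. Conversely, such a line determines $M'$. This $M'$ is stable: an invariant subspace of $\ker b'$ meets $M$ trivially, so it is supported at $j$ and is killed by the injective map $\sigma'_j$. Thus $\mathfrak P_j$ is the zero set of the section of $\mathcal O(1)\otimes\mathcal M_j$ induced by $\tau_j$.

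We check that this section is transverse to zero. Fix graded spaces $M\subset M'$. Consider the stable triples on $M'$, subject to no equations, for which $B$ and $a$ take values in $M$. They form an open set in a vector space, on which we have the map
$$
\phi=(\tau_l\sigma_l)_l\quad\text{with values in}\quad\bigoplus_l\operatorname{Hom}(M'_l,M_l).
$$
The locus $\phi|_M=0$, modulo the automorphisms of the pair $M\subset M'$, is $\mathbb P(\mathcal C)$. The remaining component of $\phi$ is our section. So it suffices to see that $\phi$ is a submersion.

A covector annihilating the image of $d\phi$ is a graded map $\zeta:M\to M'$. Varying $a$ gives $b\zeta=0$, and varying $B$ gives $B\zeta=\zeta B$ on $M$. Hence the image of $\zeta$ is a $B$-invariant subspace of $\ker b$, and $\zeta=0$ as required.

Put $y=c_1(\mathcal O(1))$. By transversality, the class of $\mathfrak P_j$ in $\mathbb P(\mathcal C)$ is $\prod_m(y-x_{j,m})$. On $\mathfrak P_j$ we have $\mathcal M'_j/\mathcal M_j=\mathcal O(-1)$, so
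$$
\Omega_{\beta+\alpha_j}=\Omega_\beta\exp\Bigl(-\sum_k\frac{(\alpha_j)_{-k}y^k}{k}\Bigr).
$$
The push-forward $\pi_*$ is computed by dividing by
$$
y^{(\mu,\alpha_j)}\prod_{l\sim j}\prod_m(y-x_{l,m})\Big/\prod_m(y-x_{j,m}),
$$
expanding in powers of $1/y$, and taking the coefficient of $y^{-1}$. By the projection formula, $p_{F_jc}$ is therefore the coefficient of $y^{-1}$ in
$$
y^{-(\alpha_j,\mu-\beta)}\exp\Bigl(-\sum_k\frac{(\alpha_j)_{-k}y^k}{k}\Bigr)\int_c\Omega_\beta\prod_{l,m}\Bigl(1-\frac{x_{l,m}}y\Bigr)^{(\alpha_j,\alpha_l)}.
$$
The integral is obtained from $p_c$ by the substitutions $h_{-k}\mapsto h_{-k}+(\alpha_j,h)y^{-k}$. In other words, it equals $\exp\bigl(\sum_k(\alpha_j)_ky^{-k}/k\bigr)p_c$. Comparison with (2.3) for $\alpha=-\alpha_j$ gives (3.2). ∎

**Proposition 3.2.** *Let $\lambda\in Y^+$, and let $Z$ be a component of $\mathfrak L(\beta)$ satisfying* (3.1). *Then $\operatorname{ev}_\lambda(p_{[Z]})$ is a positive integer.*

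*Proof.* For $\beta=0$ the value is $1$, so assume that $\beta\neq0$. Let $\mathcal A=\bigoplus_j\mathcal M_j^{\oplus(\lambda,\alpha_j)}$, restricted to $Z$. Then
$$
\operatorname{ev}_\lambda(p_{[Z]})=\int_Z\prod_{j,m}(1-x_{j,m})^{-(\lambda,\alpha_j)}=\int_Zc(\mathcal A)^{-1}=\int_{\mathbb P(\mathcal A)}c_1(\mathcal O(1))^{\dim\mathbb P(\mathcal A)}. \tag{3.3}
$$
Here $\mathcal A\ne0$, because the nilpotence of $B$ forces some $\operatorname{coker}\tau_j$ to be nonzero.

Let $I_j$ be the direct sum of one copy of $W_l$ for each path in the Dynkin diagram from $j$ to a node $l$, of length less than $\dim M$. Composing the maps $B$ along a path and then applying $b$ defines $\iota_j:M_j\to I_j$. Longer paths act as zero, so stability implies that $\iota_j$ is injective. Under $\iota$, the maps $B$ and $b$ become the restrictions of fixed shift and projection maps on $I=\bigoplus I_j$. Consequently, the subspace $\iota(M)\subset I$ determines the point of $Z$.

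Thus $\mathcal A$ is a subbundle of the trivial bundle with fiber $A=\bigoplus_j I_j^{\oplus(\lambda,\alpha_j)}$. We obtain a morphism $\mathbb P(\mathcal A)\to\mathbb P(A)$ that pulls back $\mathcal O(1)$ to $\mathcal O(1)$.

A point of $\mathcal A$ is a point of $Z$ together with $(\lambda,\alpha_j)$ vectors in each $M_j$. By (3.1), for a generic point these vectors span every $\operatorname{coker}\tau_j$. Since $a=0$ and $B$ is nilpotent, they generate $M$ under $B$. Their images in $I$ then generate $\iota(M)$ under the shift maps, and so determine the point of $Z$. Hence $\mathbb P(\mathcal A)\to\mathbb P(A)$ is injective on a dense open set, and (3.3) is the degree of its image. ∎

For $\mathfrak g=\mathfrak{sl}_2$, the image is the variety of $(\lambda,\alpha_1)\times(\mu,\alpha_1)$ matrices of rank at most $\beta_1$.

**Proposition 3.3.** *Suppose that $V(\nu)$ occurs in $V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$. Then there are distinct $z_i\in\mathbb C$ and elements $g_i\in G$ such that the bundle with data $(\lambda_i,g_i)$ at $z_i$ and $(-\nu,1)$ at $\infty$ is trivial.*

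*Proof.* For $n=1$, take $z_1=0$, $g_1=1$ and the section $z^{-\nu}$.

For $n\geq2$, choose a component $V(\kappa)$ of the product of the first $n-1$ factors such that $V(\nu)$ occurs in $V(\kappa)\otimes V(\lambda_n)$. Apply (S) and Propositions 3.1 and 3.2 with $\lambda=\kappa$ and $\mu=\lambda_n$. They verify the hypothesis of Lemma 2.4. So there is a trivial bundle $\mathcal E_0$ with data
$$
(\kappa,1)\text{ at }0,\qquad(\lambda_n,g_n)\text{ at }1,\qquad(-\nu,1)\text{ at }\infty.
$$

By induction, there is a trivial bundle with data $(\lambda_i,g_i)$ at $z_i$ for $i<n$ and $(-\kappa,1)$ at $\infty$. It has a global section $s(z)=z^{-\kappa}r(z)$, with $r$ regular at $\infty$ and $r(\infty)=1$. For small $\varepsilon\ne0$, let $\mathcal E_\varepsilon$ be the bundle with data
$$
(\lambda_i,\varepsilon^{-\kappa}g_i)\text{ at }\varepsilon z_i\ \ (i<n),\qquad(\lambda_n,g_n)\text{ at }1,\qquad(-\nu,1)\text{ at }\infty.
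$$
It coincides with $\mathcal E_0$ on $|z|>\frac13$. On $|z|<\frac23$, it is trivialized by
$$
s_\varepsilon(z)=\varepsilon^{-\kappa}s(z/\varepsilon)=z^{-\kappa}r(z/\varepsilon).
$$
On the intervening annulus, $s_\varepsilon$ extends holomorphically to $\varepsilon=0$. Its value there is $z^{-\kappa}$, which trivializes $\mathcal E_0$ on the disc. So the $\mathcal E_\varepsilon$ form a holomorphic family containing $\mathcal E_0$. By (2.2) and semicontinuity, $\mathcal E_\varepsilon$ is trivial for small $\varepsilon$. ∎

**Theorem 3.4.** *Let $G$ be a connected, simply laced, complex reductive group, let $\lambda_1,\dots,\lambda_n\in Y^+$, and let $\theta=\theta(\boldsymbol\lambda)$. Then $V(\theta)$ occurs in $V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$, and every component $V(\nu)$ satisfies $\nu\ge\theta$. In particular, the following are equivalent:*

(a) $[\lambda_1,\dots,\lambda_n]^{G^\vee}\neq0$;

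(b) *$\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ is trivial for some $\mathbf z$ and some $\mathbf g\in G^n$;*

(c) *$\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ is trivial for generic $\mathbf z$ and $\mathbf g$.*

*Proof.* As noted in Section 2, we may take $G$ simple and adjoint. By Proposition 3.3 and Lemma 2.1, every component $V(\nu)$ has $\nu\ge\theta$. By Corollary 2.3, some component $V(\kappa)$ has $\kappa\le\theta$, and so $\kappa=\theta$. Since no nonzero dominant weight is $\le0$, each of (a), (b) and (c) says that $\theta=0$. ∎

## 4. Special cases and consequences

Let $C(\boldsymbol\lambda)$ denote the set of highest weights of the components of $V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$.

*A. Two factors and nearest components.*

For dominant $\lambda_i$, the bundle depends only on the cosets $g_iB$, and its isomorphism class is unchanged by a common left translation. When $n=2$, we may thus take the generic pair to be $(1,w_0)$, where $w_0$ is the longest element of the Weyl group. The bundle is then induced from $T$, and
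$$
\theta(\lambda,\mu)=\overline{\lambda+w_0\mu}.
$$
This is the component found in [PRV]. Applying Theorem 3.4 with one more factor $V(\nu)^*$, we obtain the following.

**Theorem 4.1.** *For every $\nu\in Y^+$, the set $\{\overline{\kappa-\nu}:\kappa\in C(\boldsymbol\lambda)\}$ has a least element in the dominance order.*

*B. Descent by roots.*

The least component can be recognized by looking only at its neighbors.

**Theorem 4.2.** *If $\kappa\in C(\boldsymbol\lambda)$ and $\kappa\ne\theta(\boldsymbol\lambda)$, then $\kappa-\alpha\in C(\boldsymbol\lambda)$ for some positive root $\alpha$ of $G^\vee$.*

*Proof.* Take $G$ simple and adjoint. Suppose that $\kappa\in C(\boldsymbol\lambda)$ and that no such $\alpha$ exists. By Proposition 3.3, adding the data $(-\kappa,1)$ at $\infty$ makes the bundle trivial for $(\mathbf z,\mathbf g)$ in a dense open set. Let $s=z^{-\kappa}r$ be the global section with $r(\infty)=1$. It depends holomorphically on $\mathbf z$. With $t=1/z$, write $r=\exp(r_1t+r_2t^2+\cdots)$. Let $\mathfrak g_m$ be the eigenspace of $\operatorname{ad}\kappa$ with eigenvalue $m$.

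We claim that $r_1\in\mathfrak g_{\ge-1}$. Otherwise $E_{-\alpha}$ has a coefficient $c\neq0$ in $r_1$, for some root $\alpha$ with $(\kappa,\alpha)\ge2$. Factor $r$ into elements of $T$ and of the root subgroups, with the root $-\alpha$ last. This gives $r=r'\exp(ctE_{-\alpha})$, where $t^\alpha r't^{-\alpha}$ is regular at $t=0$ because $(\alpha,\alpha')\ge-1$ for all roots $\alpha'\ne-\alpha$. In $\mathrm{SL}_2$,
$$
\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}1&0\\ct&1\end{pmatrix}\begin{pmatrix}1&-z/c\\0&1\end{pmatrix}=\begin{pmatrix}t&-1/c\\c&0\end{pmatrix}.
$$
So $s\exp(-zE_\alpha/c)$ trivializes the bundle with data $(\alpha-\kappa,1)$ at $\infty$. By (2.1) and Theorem 3.4, $\overline{\kappa-\alpha}\in C(\boldsymbol\lambda)$.

If $(\kappa-\alpha,\alpha_j)<0$, then $(\kappa,\alpha_j)=0$. The $j$th simple reflection then fixes $\kappa$, and it replaces $\alpha$ by another root having the same pairing with $\kappa$. Iterating, we see that $\overline{\kappa-\alpha}$ equals $\kappa$ minus a positive root. This contradiction proves the claim.

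By (1.1), $s^{-1}\partial_zs=\sum_iR_i/(z-z_i)$ for certain $R_i\in\mathfrak g$ with $\sum R_i=-\kappa$. Comparing poles also gives
$$
s^{-1}\partial_{z_i}s=-R_i/(z-z_i).
$$
Expanding at $\infty$, we find that $R_i=-\partial_{z_i}r_1$, which lies in $\mathfrak g_{\ge-1}$. Hence $s'=sz^\kappa$ satisfies
$$
(s')^{-1}\partial_zs'=X/z+O(z^{-2}),\qquad X\in\mathfrak g_{-1}.
$$
Since $X$ is nilpotent and $s'$ has no monodromy, $X=0$ and $s'$ is regular at $\infty$. Thus $\mathcal E(\boldsymbol\lambda;\mathbf z,\mathbf g)$ is trivialized by $s$ on $\mathbb C$ and by $sz^\kappa$ near $\infty$. Its type is $\kappa$, and so $\kappa=\theta(\boldsymbol\lambda)$. ∎

*C. Homomorphisms.*

Let $f:H\to G$ be a homomorphism of connected, simply laced reductive groups that maps the chosen maximal torus of $H$ into $T$. Extension of the structure group takes $\mathcal E(\boldsymbol\mu;\mathbf z,\mathbf h)$ to $\mathcal E(f\boldsymbol\mu;\mathbf z,f(\mathbf h))$, and it preserves triviality. So (2.1) and Theorem 3.4 yield

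**Theorem 4.3.** *If $[\mu_1,\dots,\mu_n]^{H^\vee}\ne0$, then $[\overline{f\mu_1},\dots,\overline{f\mu_n}]^{G^\vee}\ne0$.*

For instance, $H$ may be the subgroup of maximal rank attached to any root subsystem, such as $A_8$, $D_8$ or $A_4\times A_4$ in $E_8$. The weights $\mu_i$ need only be dominant for the subsystem. The empty subsystem gives the PRV components, and subsystems of rank one give components of the kind studied by Montagard, Pasquier and Ressayre [MPR]. When $G$ is known to have the saturation property, Theorem 4.3 also follows from the corresponding statement for triangles and polygons in symmetric spaces (cf. [KLM]).

In contrast with [KS], there is no inequality between the multiplicities. The Littlewood–Richardson coefficient $c^{321}_{21,21}$ equals $2$, which gives multiplicity $4$ for $\mathrm{GL}_3\times\mathrm{GL}_3$. The corresponding multiplicity for $\mathrm{GL}_6$ is $c^{332211}_{2211,2211}=c^{642}_{42,42}=3$.

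*D. Dilations.*

Let $G$ be simple and adjoint, with fundamental weights $\omega_j$, and let $\theta=\theta(\boldsymbol\lambda)$.

**Theorem 4.4.** *If $(\theta,\alpha_j)\ge2$, then $(\kappa,\omega_j)\ge N(\theta,\omega_j)$ for all $N\geq1$ and all $\kappa\in C(N\boldsymbol\lambda)$. In particular, if $[N\lambda_1,\dots,N\lambda_n]^{G^\vee}\neq0$ for some $N\geq1$, then $\theta$ is a (possibly empty) sum of distinct fundamental weights.*

*Proof.* Let $U$ be an irreducible $G$-module whose highest weight $\chi$ is a positive multiple of $\omega_j$, and put $d=(\chi,\theta)$. Fix a generic $\mathbf g$. For generic $\mathbf z\in\mathbb C^n$, the bundle $\mathcal E_U$ is the sum of $\mathcal O(d)$ and line bundles of degree at most $d-2$. So $H^0(\mathcal E_U(-d\infty))$ is spanned by a single function $u(z)$, which we may choose to be locally holomorphic in $\mathbf z$.

The derivative $\partial u/\partial z_i$ is a section of $\mathcal E_U(z_i-d\infty)$. Only the first summand of this bundle has nonzero sections, so the derivative is proportional to $u$ at each point. Thus the line $\mathbb Cu(z)\subset U$ does not depend on $\mathbf z$. It is unchanged when $z$ and all the $z_i$ are translated together, so it does not depend on $z$ either.

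This constant line spans a subbundle of $\mathcal E_U$ of degree $d$. By (1.1), the pole orders allowed along it are multiplied by $N$ when $\boldsymbol\lambda$ is replaced by $N\boldsymbol\lambda$, so its degree becomes $Nd$. By (2.2), $(\chi,\theta(N\boldsymbol\lambda))\ge Nd$. Theorem 3.4 now gives the first assertion, and the second follows on taking $\kappa=0$. ∎

**Remark 4.5.** (a) The criterion (1.3) fails if $G$ is not simply laced. Let $G=\mathrm{SO}_5$, and let $\lambda$ be the coroot of the highest root. Applying (1.3) to the corresponding subgroup $\mathrm{SL}_2$ shows that some bundle attached to $(\lambda,\lambda,\lambda)$ is trivial. However, $V(\lambda)$ is the $5$-dimensional representation of $\mathrm{Sp}_4$, whose tensor cube has no nonzero invariant.

(b) Kapovich and Millson [KM] conjectured that for simply laced groups, $[N\lambda_1,N\lambda_2,N\lambda_3]^{G^\vee}\neq0$ and $\lambda_1+\lambda_2+\lambda_3\in Q$ together imply $[\lambda_1,\lambda_2,\lambda_3]^{G^\vee}\ne0$. Type $A$ is the theorem of Knutson and Tao [KT], and a proof in type $D$ appears in the recent preprint [O]. Neither result is used above. By Theorem 3.4, the conjecture says that for $\sum\lambda_i\in Q$, the generic bundle attached to $\boldsymbol\lambda$ is trivial whenever the one attached to $N\boldsymbol\lambda$ is. Theorem 4.4 falls short of this: it gives $(\theta,\alpha_j)\le1$ for all $j$, where the conjecture predicts $\theta=0$.

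## References

**[Be]** A. Beauville, Conformal blocks, fusion rules and the Verlinde formula, *Israel Math. Conf. Proc.* **9** (1996), 75–96.

**[Bk]** P. Belkale, Invariant theory of GL(n) and intersection theory of Grassmannians, *Int. Math. Res. Not.* (2004), no. 69, 3709–3721.

**[DW]** H. Derksen and J. Weyman, Semi-invariants of quivers and saturation for Littlewood–Richardson coefficients, *J. Amer. Math. Soc.* **13** (2000), 467–479.

**[F]** G. Faltings, Theta functions on moduli spaces of $G$-bundles, *J. Algebraic Geom.* **18** (2009), 309–369.

**[FK]** I. B. Frenkel and V. G. Kac, Basic representations of affine Lie algebras and dual resonance models, *Invent. Math.* **62** (1980), 23–66.

**[G]** A. Grothendieck, Sur la classification des fibrés holomorphes sur la sphère de Riemann, *Amer. J. Math.* **79** (1957), 121–138.

**[KLM]** M. Kapovich, B. Leeb and J. J. Millson, The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra, *Mem. Amer. Math. Soc.* **192** (2008), no. 896.

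**[KM]** M. Kapovich and J. J. Millson, Structure of the tensor product semigroup, *Asian J. Math.* **10** (2006), 493–539.

**[Ka]** M. Kashiwara, On crystal bases, in *Representations of Groups*, CMS Conf. Proc. **16**, Amer. Math. Soc., 1995, 155–197.

**[KT]** A. Knutson and T. Tao, The honeycomb model of $\mathrm{GL}_n(\mathbb C)$ tensor products I: Proof of the saturation conjecture, *J. Amer. Math. Soc.* **12** (1999), 1055–1090.

**[K]** S. Kumar, Proof of the Parthasarathy–Ranga Rao–Varadarajan conjecture, *Invent. Math.* **93** (1988), 117–130.

**[KS]** S. Kumar and J. R. Stembridge, Special isogenies and tensor product multiplicities, *Int. Math. Res. Not.* (2007).

**[M]** O. Mathieu, Construction d'un groupe de Kac–Moody et applications, *Compositio Math.* **69** (1989), 37–60.

**[MPR]** P.-L. Montagard, B. Pasquier and N. Ressayre, Two generalizations of the PRV conjecture, *Compositio Math.* **147** (2011), 1321–1336.

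**[N1]** H. Nakajima, Instantons on ALE spaces, quiver varieties, and Kac–Moody algebras, *Duke Math. J.* **76** (1994), 365–416.

**[N2]** H. Nakajima, Quiver varieties and Kac–Moody algebras, *Duke Math. J.* **91** (1998), 515–560.

**[Ne]** A. Neguţ, *Quantum Algebras and Cyclic Quiver Varieties*, Ph.D. thesis, Columbia University, 2015.

**[O]** OpenAI, Tensor saturation for even spin groups, preprint, September 2026, github.com/openai/math.

**[PRV]** K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, Representations of complex semi-simple Lie groups and Lie algebras, *Ann. of Math.* **85** (1967), 383–429.

**[S]** Y. Saito, Crystal bases and quiver varieties, *Math. Ann.* **324** (2002), 675–688.

**[TUY]** A. Tsuchiya, K. Ueno and Y. Yamada, Conformal field theory on universal family of stable curves with gauge symmetries, *Adv. Stud. Pure Math.* **19** (1989), 459–566.
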